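\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\dn}[1]{{\downarrow}_{#1}}
\newcommand{\up}[1]{{\uparrow}_{#1}}
\newcommand{\rec}[1]{\langle #1\rangle}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\lo}{\mathrm{low}}
\newcommand{\hi}{\mathrm{high}}
\newcommand{\nil}{\mathsf{nil}}
\newcommand{\A}{\mathcal{A}}

\title{Finite and Infinite Normal Forms of $\lambda$-Terms:\\
Shortest Reductions Are a Reasonable Cost Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cost of reaching finite and infinite normal forms in $\lambda$-calculus. We prove that a single deterministic algorithm computes the normal form of a term in time polynomial in the size of the term, the size of the normal form, and the length of a \emph{shortest} $\beta$-reduction between the two. The same holds for finite parts of B\"ohm trees. Hence no reduction strategy, computable or not, decides a problem more than polynomially faster than a Turing machine. Earlier bounds of this kind concern particular strategies, which can be exponentially slower than shortest reductions.
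\end{abstract}

\tableofcontents

\section{Introduction}

Ketema and Simonsen \cite{KS10} show that fair, outermost-fair, and needed-fair strategies are normalising in orthogonal, fully-extended infinitary Combinatory Reduction Systems, and thus in infinitary $\lambda$-calculus. Each of these strategies produces every finite part of a normal form after finitely many steps. The present paper asks how fast such a part can be produced, when \emph{all} strategies are allowed to compete.

The choice of strategy matters a great deal. Let $I=\lambda x.x$ and $\mathbf 2=\lambda f.\lambda x.f(fx)$, and consider
\[
U_k=(\lambda g.\,\underbrace{\mathbf 2(\mathbf 2(\cdots(\mathbf 2}_{k}\,g)\cdots)))\,I .
\]
Leftmost-outermost reduction and innermost reduction both need at least $2^k$ steps to normalise $U_k$. Yet $3k+1$ steps suffice: contract the outer redex and then work from the inside out. In general, no computable strategy always follows a shortest reduction \cite[Section 13.5]{B85}.

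A measure of time is called \emph{reasonable} if it is polynomially related to time on Turing machines \cite{SE84}. Frandsen and Sturtivant \cite{FS91} asked whether $\lambda$-calculus can be implemented in time polynomial in the input, the output, and the length of a shortest reduction. If the steps counted are L\'evy's parallel steps \cite{L80}, the answer is negative \cite{AM01}; see also \cite{LM96}. For ordinary $\beta$-steps, positive answers have been obtained one strategy at a time. Accattoli and Dal Lago \cite{AD16} treat leftmost-outermost reduction, and strong forms of call-by-value and call-by-need are treated in \cite{ACS21,BCD26}; see \cite{A18} for a survey. To the best of our knowledge, it has remained open whether some strategy is unreasonably fast, and in particular whether shortest reductions are.

\subsubsection*{Contributions}

We settle this question. The paper contains:
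\begin{itemize}
\item an algorithm that computes a normal form, or a branch of a B\"ohm tree, in time polynomial in the input, the output, and the least number of $\beta$-steps that produces the output (Theorems \ref{thm:branch} and \ref{thm:nf}), and
\item a technique for finding the outcome of an exponentially long deterministic computation, given only that a short description of it \emph{exists} (Theorem \ref{thm:replay}).
\end{itemize}
It follows that the problems decided by $\lambda$-terms in polynomially many steps, chosen in any way, are exactly those in $\mathsf P$. The result also carries over to a class of higher-order rewrite systems containing the $\mathtt{map}$ example of \cite{KS10}.

The algorithm is not a reduction strategy and does not return a shortest reduction. It writes its output without sharing, so the size of the output is part of the bound. In that respect \cite{AD16} obtains more for leftmost-outermost reduction, by returning a shared normal form.

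\subsubsection*{Layout of the paper}

Section \ref{sec:prel} fixes notation and recalls the tools we use. Section \ref{sec:over} explains the method. Section \ref{sec:out} develops \emph{outlines}, on which everything else rests. Section \ref{sec:main} derives the main results, and Section \ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prel}

\subsection{Terms, reductions, and B\"ohm trees}

We follow \cite{B85}. Our $\lambda$-terms are finite, and $|M|$ is the number of nodes of $M$. \emph{Positions} are words in which $0$ selects the body of an abstraction, and $1$ and $2$ select the function and the argument of an application. The \emph{level} $\lev(p)$ is the number of $2$s in $p$. We write $M\to^nN$ for a reduction of $n$ steps, each contracting one $\beta$-redex at an arbitrary position. If $M$ has a normal form, $\opt(M)$ is the least length of a reduction to it.

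The \emph{head} of a head normal form $\lambda x_1\ldots x_k.\,y\,N_1\cdots N_m$ consists of $k$, $y$, and $m$. Its size is $k+m+1$. A term $N$ \emph{exposes} the \emph{branch} $\nu=(i_1,\ldots,i_d)$ if there are head normal forms $N=N^0,N^1,\ldots,N^d$ such that $N^j$ is the $i_j$-th argument of $N^{j-1}$. If $M$ reduces to such an $N$, the heads of $N^0,\ldots,N^d$ are the labels along $\nu$ in the B\"ohm tree of $M$, so they do not depend on $N$. We write $\|\nu\|$ for their total size, and $\opt(M,\nu)$ for the least length of a reduction from $M$ to a term that exposes $\nu$. B\"ohm trees without $\bot$ are normal forms of infinitary $\lambda$-calculus \cite{KKSV97}.

\subsection{Compressed words}

A \emph{straight-line program} (SLP) is a list of productions $Z\to Z_1\cdots Z_k$ with $k\geq1$, one for each nonterminal $Z$, in which every $Z_j$ is a letter or an earlier nonterminal. Each $Z$ derives one word $\val(Z)$. The \emph{size} $g$ of the SLP is the total length of its right-hand sides, and $|\val(Z)|\leq2^g$.

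Our algorithms keep words in a \emph{store}: an SLP with binary productions that grows by adding a letter, concatenating two words, or taking a factor given by two indices. Concatenation adds one production and raises the height by at most one. Taking a factor adds a number of productions linear in the height and does not raise it. So a store built by $K$ operations has size $O(K^2)$.

\begin{prop}\label{prop:slp}
For factors of stored words, the following take time polynomial in the size of the store:
\begin{enumerate}
\item reading the letter at a given index,
\item computing the length of the longest common prefix of two factors,
\item finding the first occurrence of one factor in another, and
\item finding the end of the subterm that starts at a given index, if the word is a first-order term in prefix notation.
\end{enumerate}
\end{prop}

\begin{proof}
The first is immediate. Equality of words given by SLPs is decidable in polynomial time \cite{P94}, and so is the occurrence of one such word in another \cite{KRS97,Li07}. Binary search yields the second and third. For the fourth, weigh each symbol by its arity minus one. The subterm ends where the running sum first reaches $-1$. This index is found from the total weight and the least prefix weight of each nonterminal.
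\end{proof}

An \emph{elementary operation} is an operation on the store, one of these four queries, or an arithmetic operation on indices. Polynomially many elementary operations take polynomial time.

\subsection{Linear machines}

A first-order term is \emph{linear} if no variable occurs in it twice. A node of a term has an \emph{address}, its path from the root, and an \emph{index} in the prefix notation of the term. A subterm occupies an interval of indices.

\begin{defi}
A \emph{linear machine} is a finite set of rules $l\to r$, where $l$ and $r$ are linear non-variable terms with the same variables, such that no two left-hand sides have a common instance. Rules are applied at the root only. A \emph{state} is a ground term. Its \emph{run} is the maximal rewrite sequence starting in it, and its \emph{trace} is the word of rules applied in the run.
\end{defi}

A word $Y$ of rules is \emph{executable} from a term $s$, possibly containing variables, if its rules can be applied in turn. The result is written $s\cdot Y$.

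\begin{lem}\label{lem:principal}
Let $Y$ be non-empty and executable from some term. There are linear terms $l_Y$ and $r_Y$ with the same variables such that $Y$ is executable from $s$ iff $s=l_Y\theta$ for some substitution $\theta$, in which case $s\cdot Y=r_Y\theta$.
\end{lem}

\begin{proof}
This is clear for one rule. Let $Y=Y_1Y_2$. Renamed apart, $r_{Y_1}$ and $l_{Y_2}$ are linear and have a common instance. Their most general common instance is their superposition, which is linear. Apply the unifier to $l_{Y_1}$ and $r_{Y_2}$.
\end{proof}

The subterms of $s$ at the variables of $l_Y$ are the \emph{slots} of $Y$ in $s$. They are moved by $Y$ but never inspected. If a variable has address $\gamma$ in $l_Y$ and $\gamma'$ in $r_Y$, the \emph{image} of an address $\gamma\beta$ is $\gamma'\beta$. The superposition in the proof gives:
\begin{quote}
$(\ast)$ A node lies in a slot of $Y_1Y_2$ iff it lies in a slot of $Y_1$ and its image lies in a slot of $Y_2$. These two slots are nested subterms of $s\cdot Y_1$, and the slot of $Y_1Y_2$ is the smaller one.
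\end{quote}

\subsection{The interaction machine}

We use the machine of the geometry of interaction \cite{G89,M95,DR99}, in the formulation of Accattoli, Dal Lago, and Vanoni \cite{ADV20}. We write it as a linear machine $\A(M)$ for each $\lambda$-term $M$.

For each position $p$ of $M$ there are symbols $\dn p$ and $\up p$. They take a \emph{log} $\vec z$ of $\lev(p)$ arguments, and a \emph{tape} $T$. Tapes are built from a constant $\nil$, a unary symbol $\bullet$, and an infix binary symbol `$:$'. We regard them as lists of bullets and other \emph{items}. For each variable occurrence $o$ bound at $p$ there is a symbol $\rec o$ of arity $\lev(o)-\lev(p)$. We also use constants $e_1,e_2,\ldots$, which occur in no rule.

Each rule \emph{belongs to} a node of $M$. An application at $p$, an abstraction at $p$, and an occurrence $o$ bound at $p$ have, respectively, the following rules:
\begin{align*}
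\dn p(\vec z;T)&\to\dn{p1}(\vec z;\bullet T) &&\text{(A1)}&
\up{p1}(\vec z;\bullet T)&\to\up p(\vec z;T)&&\text{(A2)}\\
\up{p1}(\vec z;y:T)&\to\dn{p2}(\vec z,y;T)&&\text{(A3)}&
\up{p2}(\vec z,y;T)&\to\dn{p1}(\vec z;y:T)&&\text{(A4)}\\[1ex]
\dn p(\vec z;\bullet T)&\to\dn{p0}(\vec z;T)&&\text{(L1)}&
\up{p0}(\vec z;T)&\to\up p(\vec z;\bullet T)&&\text{(L2)}\\[1ex]
\dn o(\vec z,\vec y;T)&\to\up p(\vec z;\rec o(\vec y):T)&&\text{(V1)}&
\dn p(\vec z;\rec o(\vec y):T)&\to\up o(\vec z,\vec y;T)&&\text{(V2)}
\end{align*}
The two rules on each line are \emph{mirror images}: exchanging the sides and flipping the arrows turns one into the other.

A word is \emph{square-free} if it has no non-empty factor $YY$. The following property goes back to Danos and Regnier's study of paths in nets \cite{DR93}. Appendix \ref{app} proves it for the present machine.

\begin{prop}\label{prop:square}
Every trace of $\A(M)$ is square-free.
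\end{prop}

\section{Overview and roadmap}\label{sec:over}

\subsection{Overview of the proof technique}

The algorithm does not search for a short reduction. It evaluates $\A(M)$, whose run does not depend on any strategy but may be exponentially long. A short reduction is used only in the analysis, where it guarantees that this run is highly repetitive.

\subsubsection*{Outlines.}
If $M\to M'$, each rule of $\A(M')$ is simulated by at most five rules of $\A(M)$. A reduction of $n$ steps thus yields an SLP for the trace of $M$. The terms along the reduction may be huge, but only few of their nodes contribute to the result, so the SLP is small. This is a quantitative use of the essential positions of van Oostrom \cite{O99} and Ketema and Simonsen \cite{KS10}. Moreover, the states in which a given nonterminal is executed differ in only few subterms. We call an SLP with this property an outline.

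\subsubsection*{Replay.}
To execute a compressed word we remember earlier executions of its nonterminals. If the current state differs from a remembered one in only a few slots, we obtain the result by exchanging those slots. A word may have exponentially many slots, so we compute only those in which a difference is observed. Square-freeness ensures that a word can be aligned with the unknown outline in only few ways. This bounds both the number of executions to be remembered and the number of slots to be computed.

\subsubsection*{Prediction.}
The trace itself is unknown. We extend its known part by proposing earlier factors as continuations and testing them by replay. As in Rytter's comparison of grammars with Lempel--Ziv factorisations \cite{R03}, few extensions suffice.

\subsection{Roadmap to the results}

Lemma \ref{lem:outline} turns reductions into outlines. The rest of Section \ref{sec:out} concerns arbitrary linear machines. Lemmas \ref{lem:sit} and \ref{lem:free} draw the consequences of square-freeness, Lemmas \ref{lem:locate}--\ref{lem:test} establish replay, and Theorem \ref{thm:replay} adds prediction. Theorem \ref{thm:branch} combines Lemma \ref{lem:outline} and Theorem \ref{thm:replay}, and the remaining results follow from it.

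\section{Outlines}\label{sec:out}

\begin{defi}
Let $s$ be a state with a finite non-empty trace $W$. An \emph{outline} of $W$ is an SLP with a nonterminal $S$ deriving $W$, together with a linear term $\pi_Z$ for each of its nonterminals and letters $Z$, such that:
\begin{enumerate}
\item $s$ is an instance of $\pi_S$,
\item $\pi_t$ is the left-hand side of $t$ for each letter $t$, and
\item for each production $Z\to Z_1\cdots Z_k$ and each $j\leq k$, the word $\val(Z_1\cdots Z_{j-1})$ is executable from $\pi_Z$ and the result is an instance of $\pi_{Z_j}$.
\end{enumerate}
Its \emph{size} is that of the SLP. Its \emph{width} is the largest number of variables in any $\pi_Z$.
\end{defi}

By induction, $\val(Z)$ is executable from $\pi_Z$. The terms $\pi_Z$ may be of any size; they are never computed.

\subsection{From reductions to outlines}\label{sec:redout}

Let $M\to M'$ contract $(\lambda x.B)A$ at position $r$. For an occurrence $o$ of $x$, the machine $\A(M)$ can execute
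\begin{align*}
\dn r(\vec u;T)&\to\dn{r1}(\vec u;\bullet T)\to\dn{r10}(\vec u;T),\\
\dn o(\vec u,\vec y;T)&\to\up{r1}(\vec u;\rec o(\vec y):T)\to\dn{r2}(\vec u,\rec o(\vec y);T).
\end{align*}
We call these two-letter words and their mirror images \emph{bridges}.

Each position $p$ of $M'$ has one of three types, and an origin $\lo(p)$ in $M$:
\begin{enumerate}
\item[(i)] $p$ does not extend $r$, and $\lo(p)=p$;
\item[(ii)] $p=rq$ with $q$ a position of $B$ other than an occurrence of $x$, and $\lo(p)=r10q$;
\item[(iii)] $p=rqq'$ with $q$ an occurrence of $x$ in $B$ and $q'$ a position of $A$, and $\lo(p)=r2q'$.
\end{enumerate}
Put $\hi(r)=r$, put $\hi(rq)=r10q$ for the occurrences $q\neq\epsilon$ of $x$ in $B$, and put $\hi(p)=\lo(p)$ otherwise. The nodes at $p$ and $\lo(p)$ are of the same kind, $\lo$ commutes with taking binders, and $\hi(pi)=\lo(p)i$ for each child $pi$ of $p$.

A log at a position of type (iii) has the form $\vec u,\vec y,\vec v$, with parts of lengths $\lev(r)$, $\lev(q)$, and $\lev(q')$. To \emph{pack} it is to replace $\vec y$ by the single term $\rec{r10q}(\vec y)$. Define a homomorphism $h$ from the terms of $\A(M')$ to those of $\A(M)$ by:
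\begin{itemize}
\item $\dn p$ becomes $\dn{\lo(p)}$, and the log is packed if $p$ has type (iii);
\item $\up p$ becomes $\up{\hi(p)}$, and the log is packed if $p$ has type (iii) with $q'\neq\epsilon$;
\item $\rec o$ becomes $\rec{\lo(o)}$, and its arguments are packed if $o$ has type (iii) and its binder has type (i). In that case the arguments form a final segment of a log at $o$ that includes $\vec y$.
\end{itemize}
Variables and all other symbols are fixed. No argument is copied or erased, so $h$ maps a linear term to a linear term with the same variables.

\begin{lem}\label{lem:step}
For each rule $t:l\to l'$ of $\A(M')$ there is a word $\eta(t)$ with $h(l)\cdot\eta(t)=h(l')$. If $t$ belongs to $p$, then $\eta(t)$ consists of the rule of the same name belonging to $\lo(p)$, followed by at most two bridges.
\end{lem}

\begin{proof}
By the definition of $h$ and the bridges, $h(\dn p(\vec z;T))$ is reached from the corresponding term at $\dn{\hi(p)}$ by at most two bridges. Symmetrically, $h(\up p(\vec z;T))$ is reached from the corresponding term at $\up{\lo(p)}$.

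Let $p$ be an application or abstraction. Then $l$ has root $\dn p$ or $\up{pi}$, so $h(l)$ has root $\dn{\lo(p)}$ or $\up{\lo(p)i}$. In both cases the log is packed exactly if $p$ has type (iii). The rule of $\lo(p)$ therefore applies. It leads to $\dn{\hi(pj)}$ for some child $pj$, or to $\up{\lo(p)}$, and the bridges lead on to $h(l')$.

Let $p$ be a bound occurrence. The rules (V1) and (V2) split the log at the level of the binder, so we must check that packing respects this split. If $p$ has type (i) or (ii), nothing is packed. If $p$ has type (iii), its binder is not of type (ii), since substitution avoids capture. If the binder lies in the same copy of $A$, the packed part belongs to the log of the binder. If the binder has type (i), the packed part belongs to the arguments of $\rec p$. Both agree with the definition of $h$. Bridges at $p$ or at its binder complete the simulation.
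\end{proof}

Now let $M_0\to\cdots\to M_n$ with $M_0$ an abstraction, so that no step occurs at the root. Let $h_i$ and $\eta_i$ be the maps of the $i$-th step, and put $H_i=h_1\circ\cdots\circ h_i$. Call a state \emph{final} if it has the form $\up\epsilon(;T)$, or $\dn p(\vec z;\nil)$ with $p$ an abstraction. No rule applies to a final state. Each $H_i$ preserves both forms, as well as the form $\dn\epsilon(;T)$.

\begin{lem}\label{lem:outline}
Suppose the run of $s$ in $\A(M_n)$ ends in a final state $s'$ after $L\geq1$ steps, and that its rules belong to nodes in a prefix-closed set of $a$ positions. Then the run of $H_n(s)$ in $\A(M_0)$ ends in $H_n(s')$, and its trace has an outline of size $O(L+n(a+n))$ and width $O(a+n)$.
\end{lem}

\begin{proof}
Let $t_1\cdots t_L$ be the trace of $s$. Take the productions
\[
S\to(n,t_1)\cdots(n,t_L),\qquad (i,t)\to(i-1,t'_1)\cdots(i-1,t'_k),
\]
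where $t$ is a rule of $\A(M_i)$, $\eta_i(t)=t_1'\cdots t_k'$, and $(0,t)$ is the letter $t$. Keep only those reachable from $S$. Let $\pi_S=H_n(s)$, and let $\pi_{(i,t)}$ be the image under $H_i$ of the left-hand side of $t$. Homomorphisms preserve being an instance. So by Lemma \ref{lem:step} and induction on $i$, for $t:l\to l'$ the word $\val(i,t)$ leads from $H_i(l)$ to $H_i(l')$, and the conditions on an outline hold. The run of $H_n(s)$ reaches $H_n(s')$, which is final.

It remains to count. Let $V_i$ be the prefix closure of the nodes of the rules $t$ with $(i,t)$ reachable, and let $a_i$ be the number of applications and abstractions in $V_i$. Then $a_n\leq a$. We claim that $a_{i-1}\leq a_i+2$.

Let the $i$-th step occur at $r$, and let $t$ belong to $p\in V_i$. The rules of $\eta_i(t)$ belong to $\lo(p)$, to $r$ or $r1$, or to occurrences $r10q$ of $x$ for which $rq$ is $p$, the binder of $p$, or a child of $p$. Every prefix of these positions that is an application or abstraction is $r$, $r1$, or $\lo(p')$ for a prefix $p'$ of $p$ of the same kind. This proves the claim.

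Thus $a_i\leq a+2n$ for all $i$. So $V_i$ has at most $2(a+2n)+1$ elements, each of level at most $a+2n$. A node has at most four rules, $\eta_i(t)$ has at most five letters, and a rule of a node at level $\ell$ has at most $\ell+2$ variables. The bounds follow.
\end{proof}

\subsection{Situations}

For the remainder of this section, fix a linear machine and a state whose trace $W$ is finite and square-free and has an outline of size $g$ and width $w$. The algorithms do not know the outline.

Let $J$ be an occurrence of a non-empty word $Y$ in $W$. Consider the lowest node in the derivation tree of $W$ whose yield contains $J$. Its label $Z$, together with the offset of $J$ in $\val(Z)$, is the \emph{situation} of $J$. Let $\pi_J$ be the result of executing from $\pi_Z$ the part of $\val(Z)$ before $J$. It depends only on the situation.

\begin{lem}\label{lem:sit}\leavevmode
\begin{enumerate}
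\item The term $\pi_J$ is linear and has at most $w$ variables. The word $Y$ is executable from it, and the state at the start of $J$ is an instance of it.
\item If $J'$ is a non-empty part of $J$ and $X$ is the part of $Y$ before $J'$, then $\pi_J\cdot X$ is an instance of $\pi_{J'}$.
\item If $|Y|\geq2$, the occurrences of $Y$ in $W$ have at most $g$ situations.
\end{enumerate}
\end{lem}

\begin{proof}
Rules preserve linearity and the set of variables, and rewriting is stable under substitution. The first two items therefore follow by applying the definition of an outline down a path in the derivation tree, starting from the root and from the node of $J$, respectively.

If $|Y|\geq2$, then $J$ straddles the boundary between two consecutive children of its node. The productions have at most $g$ such boundaries in total. Two different occurrences of $Y$ in $\val(Z)$ that straddle the same boundary would overlap, and overlapping occurrences of a word yield a square.
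\end{proof}

Call an address \emph{free for $Y$} if it extends the address of a variable of $\pi_J$ for some occurrence $J$ of $Y$ in $W$.

\begin{lem}\label{lem:free}\leavevmode
\begin{enumerate}
\item Each address free for $Y$ extends the address of a variable of $l_Y$. If $|Y|\geq2$, at most $gw$ variables of $l_Y$ arise in this way.
\item If $\alpha$ is free for $Y_1Y_2$, with $Y_1$ and $Y_2$ non-empty, then $\alpha$ is free for $Y_1$ and its image under $Y_1$ is free for $Y_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Each $\pi_J$ is an instance of $l_Y$, so each of its variables lies at or below exactly one variable of $l_Y$. There are at most $g$ terms $\pi_J$, each with at most $w$ variables.

For the second item, let $\alpha$ extend the address of a variable $z$ of $\pi_J$, and split $J$ into $J_1$ and $J_2$. The image of $\alpha$ extends the address of $z$ in $\pi_J\cdot Y_1$. By Lemma \ref{lem:sit}(2), $\pi_J$ is an instance of $\pi_{J_1}$ and $\pi_J\cdot Y_1$ is an instance of $\pi_{J_2}$. In both terms $z$ therefore lies at or below a variable of the more general term.
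\end{proof}

\subsection{Replay}

Suppose we are given an SLP with binary productions whose letters are rules, and a state of the run. We wish to decide whether a nonterminal is executable from that state. We identify nonterminals with their values, and keep states in a store in prefix notation. The procedures take a parameter $b$. Their answers are correct for every $b$, but the bounds on their cost assume $b\geq g,w$.

An \emph{entry} for $Y$ records a successful execution. It consists of a \emph{source} $s$, the \emph{target} $s\cdot Y$, and one of three justifications:
\begin{itemize}
\item In a \emph{basic} entry, $Y$ is a single rule.
\item In a \emph{split} entry, $Y\to Y_1Y_2$ is a production. The entry points to an entry for $Y_1$ with source $s$ and an entry for $Y_2$ with source $s\cdot Y_1$.
\item A \emph{copy} entry points to a split entry for $Y$, with source $s_0$. It lists at most $b$ slots such that $s$ arises from $s_0$ by replacing these slots. For each of them it gives the intervals occupied in $s_0$, $s$, $s_0\cdot Y$, and $s\cdot Y$.
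\end{itemize}

\subsubsection*{Locating a slot.}
Given an entry $e$ and an index $i$ in its source, \textsc{Locate}$(e,i)$ returns the intervals that the slot containing $i$ occupies in the source and the target, or it gives up. Each split entry has a table of slots, and all tables are emptied before a top-level call.
\begin{itemize}
\item If $e$ is basic, parse the source and target against the rule, using Proposition \ref{prop:slp}(4). Give up if $i$ lies in no slot.
\item If $e$ is a copy and $i$ lies in a listed slot, return that slot. Otherwise call \textsc{Locate} on the split entry, at the node with the same address, and translate the answer back. Indices are translated by adding the differences in length of the preceding listed slots.
\item If $e$ is split and $i$ lies in a slot in its table, return that slot. Otherwise call \textsc{Locate} on the first entry at $i$, and then on the second at the image of $i$. Combine the answers by $(\ast)$, and add the result to the table. Give up if the table now has more than $b^2$ slots.
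\end{itemize}
Giving up ends the top-level call.

\begin{lem}\label{lem:locate}
If there are $E$ entries, a top-level call of \textsc{Locate} causes $O(Eb^2)$ calls, and any answer is correct. If $b\geq g,w$ and the address of $i$ is free for the word of $e$, it does not give up.
\end{lem}

\begin{proof}
Correctness follows from $(\ast)$ and Lemma \ref{lem:principal}. Consider the calls on split entries that are not answered from a table. Each of them adds a slot to a table or is pending when the procedure gives up, and pending calls concern distinct entries. So there are $O(Eb^2)$ of them. Each makes two calls, and each of these passes through at most one copy entry before reaching a basic or split one.

Suppose the address is free. Passing from a copy entry to its split entry changes neither the word nor the address. By Lemma \ref{lem:free}(2), every call therefore concerns an address that is free for the word of its entry. By Lemma \ref{lem:free}(1), that address lies in a slot, and no table receives more than $gw\leq b^2$ slots.
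\end{proof}

\subsubsection*{Comparing states.}
Given a split entry $e$ for $Y$ with source $s_0$, and a state $s$, \textsc{Compare}$(e,s)$ scans $s_0$ and $s$ in parallel. It finds the next mismatch by a longest-common-prefix query and calls \textsc{Locate} on $e$ at the mismatch. It then skips the returned slot in $s_0$ and the subterm with the same address in $s$, and continues. That subterm can be found because the slot starts within the stretch just matched, or at the mismatch.

The procedure fails if \textsc{Locate} gives up or more than $b$ slots are needed. If it reaches the end, it builds $s\cdot Y$ by making the same replacements in $s_0\cdot Y$, and returns a copy entry.

\begin{lem}\label{lem:compare}
Any entry returned by \textsc{Compare} is correct. If $b\geq g,w$, and $s_0$ and $s$ are the states at the start of two occurrences of $Y$ with the same situation, then \textsc{Compare} succeeds.
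\end{lem}

\begin{proof}
Replacing slots in an instance of $l_Y$ yields an instance of $l_Y$, so correctness follows from Lemma \ref{lem:principal}. In the stated case, $s_0$ and $s$ are instances of the same $\pi_J$. The two scans are always at equal addresses, so each mismatch lies at or below a variable of $\pi_J$. Its address is thus free, and \textsc{Locate} returns a slot. That slot contains the whole subterm at the variable. Hence at most $w$ slots are needed.
\end{proof}

\subsubsection*{Testing a word.}
The procedure \textsc{Test}$(Y,s)$ returns an entry for $Y$ with source $s$, or rejects. If $Y$ is a rule, it applies the rule or rejects. If $Y\to Y_1Y_2$, it first runs \textsc{Compare} against every existing split entry for $Y$. If all comparisons fail, we speak of a \emph{miss}. It then calls \textsc{Test}$(Y_1,s)$ and \textsc{Test}$(Y_2,s\cdot Y_1)$, and returns a new split entry. A rejection ends the top-level call.

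\begin{lem}\label{lem:test}
Started without entries, \textsc{Test}$(Y,s)$ decides whether $Y$ is executable from $s$ and, if so, computes $s\cdot Y$. If $s$ is a state of the run, $b\geq g,w$, and the given SLP has $m$ nonterminals, it uses a number of elementary operations polynomial in $m$, $b$, and the size of the machine.
\end{lem}

\begin{proof}
Correctness is immediate. Since the machine is deterministic, every call starts in a state of the run, and every entry corresponds to an occurrence of its word in $W$.

Calls for the same nonterminal are not nested. So if two split entries for one nonterminal had the same situation, the first would have been available when the call creating the second began. By Lemma \ref{lem:compare}, that call would not have been a miss. By Lemma \ref{lem:sit}(3) there are therefore at most $mg$ split entries. Every miss creates a split entry, except for at most $m$ that are pending at a rejection. Hence there are $O(mg)$ calls and entries. Each call makes at most $g$ comparisons, and each comparison makes at most $b+1$ top-level calls of \textsc{Locate}. Lemma \ref{lem:locate} completes the proof.
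\end{proof}

\subsection{Prediction}

\begin{thm}\label{thm:replay}
There is an algorithm that takes a linear machine, a stored state $s$, and a number $b$, and that returns the last state of the run of $s$ whenever it halts. If the trace of $s$ is finite and square-free and has an outline of size and width at most $b$, the algorithm halts after a number of elementary operations polynomial in $b$ and the size of the machine.
\end{thm}

\begin{proof}
We maintain a prefix $U$ of the trace $W$, initially empty, and the state $s\cdot U$. The word $U$ has a store of its own. If no rule applies to $s\cdot U$, we stop. Otherwise we perform a \emph{round}:
\begin{enumerate}
\item Let $V$ be the rule that applies.
\item List the factors of $U$ of length $2|V|$ that begin with $V$, and test each from $s\cdot U$. If one is executable, let it be the new $V$ and repeat this step.
\item Replace $U$ by $UV$, and update the state.
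\end{enumerate}
Productions added to the store of $U$ for other purposes are discarded. The invariant shows that any result is correct.

We first count the rounds. Traverse the derivation tree of the outline from left to right, expanding each nonterminal only the first time it is met. This cuts $W$ into at most $g$ phrases. Each phrase is a letter or has an occurrence that ends before the phrase begins. Suppose a round starts inside a phrase, of which $\ell\geq2$ letters remain. These letters form a factor of $U$, so the second step ends only when $2|V|>\ell$. As $|W|\leq2^g$, at most $g+1$ rounds start in each phrase. There are thus $O(g^2)$ rounds, and the store of $U$ has size polynomial in $g$.

Within a round, $V$ doubles at most $g$ times. Every factor of $U$ of length $2|V|$ straddles the boundary between $X_1$ and $X_2$ for some production $X\to X_1X_2$ used in deriving $U$. It therefore lies in the part of $\val(X)$ within distance $2|V|$ of this boundary. That part has length at most $4|V|$ and is square-free, so it contains at most four occurrences of $V$. We find them by Proposition \ref{prop:slp}(3). This gives polynomially many candidates, each with an SLP of polynomial size, and Lemma \ref{lem:test} applies to each.
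\end{proof}

\section{The cost of normalisation}\label{sec:main}

\subsection{B\"ohm trees}

\begin{thm}\label{thm:branch}
There is a deterministic algorithm that, given a $\lambda$-term $M$ and a branch $\nu$ exposed by some reduct of $M$, computes the labels of the B\"ohm tree of $M$ along $\nu$ in time polynomial in $|M|$, $\|\nu\|$, and $\opt(M,\nu)$.
\end{thm}

\begin{proof}
By abstracting over the free variables and one fresh variable, we may assume that $M$ is a closed abstraction. Let $\nu=(i_1,\ldots,i_d)$, let $n=\opt(M,\nu)$, and let $M\to^nN$ with $N$ exposing $\nu$. Let $N^j$ occur at position $p_j$ in $N$, and note that $\lev(p_j)=j$. We first show how to read the heads from runs of $\A(N)$, and then replace these by runs of $\A(M)$.

\emph{Reading $N$.} We construct lists $D_0,\ldots,D_d$, with $D_0$ empty and $D_j$ ending in the item $e_j$ for $j>0$, such that for all tapes $T$
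\begin{equation}\label{eq:access}
\dn\epsilon(;D_jT)\to^*\dn{p_j}(e_1,\ldots,e_j;T).
\end{equation}
By taking mirror images, also $\up{p_j}(e_1,\ldots,e_j;T)\to^*\up\epsilon(;D_jT)$.

Suppose that $D_0,\ldots,D_j$ have been constructed. Let $N^j=\lambda x_1\ldots x_k.\,y\,N_1\cdots N_m$, and let the head occurrence $o$ of $y$ be bound by the $c$-th abstraction of $N^{j'}$, where $j'\leq j$. Run the machine from $\dn\epsilon(;D_j\bullet^{k'}\nil)$ for $k'=0,1,2,\ldots$ in turn. If $k'<k$, the run ends at an abstraction with empty tape. If $k'=k$, it reaches $\dn o(e_1,\ldots,e_j;\bullet^m\nil)$, jumps to the binder, climbs to $p_{j'}$, and ends in
\[
\up\epsilon(;D_{j'}\,\bullet^{c-1}\,\rho:\bullet^m\,\nil),\qquad\text{where }\rho=\rec o(e_{j'+1},\ldots,e_j).
\]
This reveals $k$. The item $\rho$ is the last one on the tape, and the bullets around it give $c$ and $m$. The item before it is $e_{j'}$, or is absent if $j'=0$. We have thus read the head of $N^j$ without looking inside $\rho$.

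If $j<d$, let $D_{j+1}$ consist of $D_{j'}$, then $c-1$ bullets, the item $\rho$, a further $i_{j+1}-1$ bullets, and the item $e_{j+1}$. From $\dn\epsilon(;D_{j+1}T)$ the machine reaches $p_{j'}$, descends to the binder, returns to $o$ by (V2), climbs $i_{j+1}-1$ applications, and enters $N^{j+1}$ by (A3). So \eqref{eq:access} holds for $j+1$.

By induction, the length of \eqref{eq:access}, which equals the length of $D_j$, is at most twice the total size of the heads of $N^0,\ldots,N^{j-1}$. So there are at most $\|\nu\|$ runs, each of length $O(\|\nu\|)$ and ending in a final state. Their rules belong to the nodes of the heads of $N^0,\ldots,N^d$. These nodes form a prefix-closed set of $\|\nu\|$ positions.

\emph{Reading $M$.} The algorithm performs the same procedure on $\A(M)$, computing the last state of each run by Theorem \ref{thm:replay}. Runs with an empty trace end at once. The homomorphism $H_n$ of the reduction $M\to^nN$ fixes $\bullet$, $:$, $\nil$, and the constants $e_j$. By Lemma \ref{lem:outline} and induction, the initial and last state of each run are the images under $H_n$ of those for $N$. The procedure therefore reads the same heads. The items $H_n(\rho)$ may be exponentially large, but they stay in the store and are only copied.

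By Lemma \ref{lem:outline} and Proposition \ref{prop:square}, Theorem \ref{thm:replay} applies to all runs as soon as $b\geq C(n+\|\nu\|)^2$, for an absolute constant $C$. For such $b$, the whole procedure uses polynomially many elementary operations in $b+|M|$. Hence it takes time at most $q(b+|M|)$ for a fixed polynomial $q$.

Finally, try $b=1,2,4,\ldots$, abandoning each attempt after time $q(b+|M|)$. An attempt that finishes is correct whatever $b$ is, and the first sufficiently large $b$ finishes.
\end{proof}

Applying the theorem to each node, any finite part of an infinite normal form given by a B\"ohm tree is computed in time polynomial in $|M|$, the size of that part, and the length of a shortest reduction producing it.

\subsection{Normal forms and polynomial time}

\begin{thm}\label{thm:nf}
There is a deterministic algorithm that, given a $\lambda$-term $M$ with normal form $N$, computes $N$ in time polynomial in $|M|$, $|N|$, and $\opt(M)$.
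\end{thm}

\begin{proof}
Explore the B\"ohm tree of $M$ from the root, using Theorem \ref{thm:branch}. Each label gives the number of children of its node. There are at most $|N|$ branches $\nu$, and each satisfies $\|\nu\|\leq|N|$ and $\opt(M,\nu)\leq\opt(M)$.
\end{proof}

Write $\ulcorner u\urcorner$ for the Scott encoding of a string $u$. A closed term $Q$ \emph{decides} a language $\mathcal L$ if $Q\ulcorner u\urcorner$ has normal form $\lambda xy.x$ for $u\in\mathcal L$, and $\lambda xy.y$ otherwise.

\begin{cor}
Let $f(k)\geq k+2$. A language is decidable by a deterministic Turing machine in time $f^{O(1)}$ iff it is decided by a term $Q$ with $\opt(Q\ulcorner u\urcorner)\leq f(|u|)^{O(1)}$. In particular, the languages decided in polynomially many $\beta$-steps are those in $\mathsf P$.
\end{cor}

\begin{proof}
A Turing machine running for $t$ steps on $u$ is simulated by a fixed term in $O(t+|u|)$ $\beta$-steps \cite{DA17}. The converse is Theorem \ref{thm:nf}.
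\end{proof}

No strategy takes fewer than $\opt(M)$ steps. So the bound of Theorem \ref{thm:nf} also holds with the number of steps of any strategy in place of $\opt(M)$, and the algorithm is the same for all of them.

\subsection{Higher-order case systems}

We use the notation of Combinatory Reduction Systems as in \cite{KS10}. A \emph{parameter} is a meta-term $[x_1]\cdots[x_k]Z(x_1,\ldots,x_k)$ with $k\geq0$. A \emph{case system} has a finite signature, divided into constructors $c_1,\ldots,c_m$ and defined symbols, and finitely many left-linear rules with finite right-hand sides. Each rule has a defined symbol at the root of its left-hand side. Each defined symbol $f$ is of one of two kinds:
\begin{itemize}
\item it has a single rule, whose arguments are parameters, or
\item it has a distinguished argument and at most one rule for each constructor. In this rule the distinguished argument is the constructor applied to parameters, and the other arguments are parameters.
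\end{itemize}

\begin{cor}\label{cor:case}
Fix a case system. Suppose that a finite term $s$ reduces in $n$ steps to a term having constructors at position $p$ and all its prefixes. Then these constructors can be computed from $s$ and $p$ in time polynomial in $|s|$, $|p|$, and $n$.
\end{cor}

\begin{proof}
Treat meta-variables as variables and translate into $\lambda$-calculus by
\begin{gather*}
\overline x=x,\qquad\overline{[x]s}=\lambda x.\overline s,\qquad\overline{Z(\vec s)}=Z\,\overline{s_1}\cdots\overline{s_k},\\
\overline{c_i(\vec s)}=\lambda z_1\ldots z_m.\,z_i\,\overline{s_1}\cdots\overline{s_k},\qquad\overline{f(\vec s)}=F_f\,\overline{s_1}\cdots\overline{s_k}.
\end{gather*}
Name the meta-variables in the arguments of $f$ uniformly $\vec Y$, and those under the constructor $\vec X$. By the multiple fixed point theorem in its reduction form, we can choose closed terms $F_f$ as follows. If $f$ is of the first kind, with right-hand side $r$, then $F_f\to^*\lambda\vec Y.\overline r$. If $f$ has distinguished argument $j$, then $F_f\to^*\lambda\vec Y.\,Y_j\,G_1\cdots G_m$. Here $G_i=\lambda\vec X.\overline{r_i}$ if the rule for $c_i$ has right-hand side $r_i$, and $G_i=I$ if there is no such rule.

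The translation of a redex then reduces, in a bounded number of steps, to $\overline r$ with abstractions substituted for its meta-variables. Contract the redexes at the occurrences of these meta-variables, innermost occurrences first. This takes a bounded number of further steps and yields the translation of the contractum. So $\overline s$ reduces in $O(n)$ steps to a term exposing the branch $p$, with $\|p\|=O(|p|+1)$. The heads along $p$ name the constructors, and Theorem \ref{thm:branch} applies.
\end{proof}

\subsection{Examples}

\begin{exa}
The term $U_k$ of the introduction has size $O(k)$ and normal form $I$, and $\opt(U_k)\leq3k+1$. The algorithm normalises it in time polynomial in $k$. The guarantee of \cite{AD16} refers to the leftmost-outermost reduction and is exponential here. The same happens for the infinite normal form of $\Theta(\lambda s.\lambda c.\,c\,U_k\,s)$, with $\Theta$ Turing's fixed point combinator. Its first $d$ elements are computed in time polynomial in $k$ and $d$.
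\end{exa}

\begin{exa}
The rules for $\mathtt{map}$, $\mathtt{hd}$, and $\mathtt{tl}$ in the introduction of \cite{KS10} form a case system. It remains one after adding generators of infinite lists, such as $\mathtt{from}(X)\to\mathtt{cons}(X,\mathtt{from}(\mathtt s(X)))$. A reduction may simplify a mapped function under its binder before it is copied, or copy it first, and may choose differently at each occurrence. By Corollary \ref{cor:case}, one evaluator produces each constructor of the result within a polynomial of the best such choice.
\end{exa}

\section{Conclusion and suggestions for future work}\label{sec:concl}

We have shown that the least number of $\beta$-steps is a reasonable measure of time, for finite normal forms and for finite parts of B\"ohm trees. Although no computable strategy is optimal, one evaluator is polynomially competitive with all strategies. The proof uses a short reduction only to show that the run of the interaction machine has a small outline, and then exploits the outline without finding it.

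We have not tried to lower the degree of the polynomial, which is large. Three further questions remain. The first is whether a shared representation of the normal form, with a polynomial-time equality test, can be computed in time polynomial in $|M|$ and $\opt(M)$ alone. The second is whether a reduction of length polynomial in the shortest one can be found efficiently. The third is whether Corollary \ref{cor:case} extends to all finite, orthogonal, fully-extended systems, including those without a sequential matching order.

\begin{thebibliography}{99}

\bibitem{A18} B.~Accattoli. (In)Efficiency and reasonable cost models. \emph{Electronic Notes in Theoretical Computer Science}, 338, 2018.

\bibitem{ACS21} B.~Accattoli, A.~Condoluci, and C.~Sacerdoti Coen. Strong call-by-value is reasonable, implosively. In \emph{LICS}, 2021.

\bibitem{AD16} B.~Accattoli and U.~Dal Lago. (Leftmost-outermost) beta reduction is invariant, indeed. \emph{Logical Methods in Computer Science}, 12(1), 2016.

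\bibitem{ADV20} B.~Accattoli, U.~Dal Lago, and G.~Vanoni. The machinery of interaction. In \emph{PPDP}, 2020.

\bibitem{AM01} A.~Asperti and H.~G. Mairson. Parallel beta reduction is not elementary recursive. \emph{Information and Computation}, 170(1), 2001.

\bibitem{B85} H.~P. Barendregt. \emph{The Lambda Calculus: Its Syntax and Semantics}. North-Holland, revised edition, 1984.

\bibitem{BCD26} M.~Biernacka, W.~Charatonik, and T.~Drab. A simple and efficient implementation of strong call by need by an abstract machine. arXiv:2603.21949, 2026.

\bibitem{DA17} U.~Dal Lago and B.~Accattoli. Encoding Turing machines into the deterministic lambda-calculus. arXiv:1711.10078, 2017.

\bibitem{DR93} V.~Danos and L.~Regnier. Local and asynchronous beta-reduction (an analysis of Girard's execution formula). In \emph{LICS}, 1993.

\bibitem{DR99} V.~Danos and L.~Regnier. Reversible, irreversible and optimal $\lambda$-machines. \emph{Theoretical Computer Science}, 227, 1999.

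\bibitem{FS91} G.~S. Frandsen and C.~Sturtivant. What is an efficient implementation of the $\lambda$-calculus? In \emph{FPCA}, 1991.

\bibitem{G89} J.-Y. Girard. Geometry of interaction I: Interpretation of System F. In \emph{Logic Colloquium '88}. North-Holland, 1989.

\bibitem{KRS97} M.~Karpinski, W.~Rytter, and A.~Shinohara. An efficient pattern-matching algorithm for strings with short descriptions. \emph{Nordic Journal of Computing}, 4(2), 1997.

\bibitem{KKSV97} J.~R. Kennaway, J.~W. Klop, M.~R. Sleep, and F.-J. de~Vries. Infinitary lambda calculus. \emph{Theoretical Computer Science}, 175(1), 1997.

\bibitem{KS10} J.~Ketema and J.~G. Simonsen. Infinitary Combinatory Reduction Systems: Normalising reduction strategies. \emph{Logical Methods in Computer Science}, 6(1:7), 2010.

\bibitem{LM96} J.~L. Lawall and H.~G. Mairson. Optimality and inefficiency: What isn't a cost model of the lambda calculus? In \emph{ICFP}, 1996.

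\bibitem{L80} J.-J. L\'evy. Optimal reductions in the lambda-calculus. In \emph{To H.~B. Curry: Essays on Combinatory Logic, Lambda Calculus and Formalism}. Academic Press, 1980.

\bibitem{Li07} Y.~Lifshits. Processing compressed texts: A tractability border. In \emph{CPM}, 2007.

\bibitem{M95} I.~Mackie. The geometry of interaction machine. In \emph{POPL}, 1995.

\bibitem{O99} V.~van Oostrom. Normalisation in weakly orthogonal rewriting. In \emph{RTA}, 1999.

\bibitem{P94} W.~Plandowski. Testing equivalence of morphisms on context-free languages. In \emph{ESA}, 1994.

\bibitem{R03} W.~Rytter. Application of Lempel--Ziv factorization to the approximation of grammar-based compression. \emph{Theoretical Computer Science}, 302, 2003.

\bibitem{SE84} C.~Slot and P.~van Emde Boas. On tape versus core: An application of space efficient perfect hash functions to the invariance of space. In \emph{STOC}, 1984.

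\end{thebibliography}

\appendix

\section{Proof of Proposition \ref{prop:square}}\label{app}

For the induction we allow slightly more general machines. The symbols $\rec o$ may be any symbols of the right arities, provided that distinct occurrences \emph{of the same binder} receive distinct symbols. Terms may be open; free occurrences have no rules.

A \emph{loop} is a non-empty word each of whose rotations is executable from some state and leads to a state with the same root symbol. If $YY$ is executable and $Y$ is non-empty, then $Y$ is a loop. So it suffices to show that there are no loops. Suppose otherwise, and choose a term $M$ and a loop $Y$ with $|Y|$ minimal and, subject to that, $|M|$ minimal. Every rule changes the root symbol, so $|Y|\geq2$. We read $Y$ cyclically.

\emph{The loop crosses a head redex.} No rule leads to $\dn\epsilon$ and no rule leaves $\up\epsilon$, so $Y$ meets neither symbol. If $M$ were an abstraction, $Y$ would use no rule of the root or of the occurrences it binds, and would be a loop of the body. A free variable has no rules. So $M$ is an application $FG$.

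The only rule leaving $G$ is (A4) at the root. If $Y$ did not use it, $Y$ would be a loop of $F$ or, after dropping the first log entry, a loop of $G$. So $Y$ uses this rule. The machine then descends by (A1) to the head of $M$. The head is not a variable, since that variable would be free and the machine would stop. Hence $M=(\lambda x.B)\,A\,A_2\cdots A_m$, and $Y$ meets $\dn{r1}$, where $r$ is the position of the head redex. Note that $\lev(r)=0$ and that all free variables of $A$ are free in $M$. Let $M'=B[x:=A]\,A_2\cdots A_m$, where each bound occurrence inherits the symbol of its origin.

\emph{The loop splits into bridges and other rules.} Consider the rules of $r$, of $r1$, and of the occurrences of $x$. Each of them enters $\dn{r1}$ or $\up{r1}$ or leaves one of these symbols. Any two consecutive letters of $Y$ are executable, so the top of the tape forces these rules to occur in pairs: (A1)(L1), (L2)(A2), (V1)(A3), and (A4)(V2). These pairs are the bridges of Section \ref{sec:redout}. At least one bridge occurs in $Y$. At most two occur in a row, so $Y$ also contains some other rule.

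The loop enters and leaves $A$ only by bridges. Consider a visit to $A$ that begins with (V1) at an occurrence $o$ of $x$ and ends with (V2) at an occurrence $o'$. Some rotation of $Y$ contains the whole visit. On entry, the first log entry is set to a term with root $\rec o$. It is not moved during the visit, since all binders used lie inside $A$. Therefore $\rec o=\rec{o'}$, and so $o=o'$. Assign the visit to the copy of $A$ that replaces $o$ in $M'$.

\emph{A shorter loop.} Delete the bridges from $Y$. Replace every other rule by the corresponding rule of $M'$, using the assigned copy for rules inside $A$. This gives a non-empty word $Y'$ shorter than $Y$.

Take any rotation of $Y'$, and an execution of the corresponding rotation of $Y$. Translate its states, other than those in the middle of a bridge, as follows. Outside $A$, rename the position. During a visit assigned to $o$, move to the copy for $o$ and replace the log $\rec o(\vec y),\vec v$ by $\vec y,\vec v$. The log does have this form: its first entry was either created when the visit began or, if the rotation starts during the visit, is matched by (V2) when the visit ends.

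Under this translation the two ends of each bridge become the same state, and every other step becomes the corresponding step of $M'$. The first and last states again have the same root symbol. So $Y'$ is a loop of $M'$, contradicting the minimality of $|Y|$. \qed

\end{document}
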